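\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand\C{\mathbf{C}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\renewcommand\P{\mathbf{P}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\ord{\operatorname{ord}}
\newcommand\diam{\operatorname{diam}}
\newcommand\MP{\mathrm{MP}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\head[1]{\par\bigskip\noindent\textbf{#1}}

\begin{document}

\title{Algebraic points in degenerate Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial over the function field of a complex variety, and let $a$ be a point with infinite orbit. We show that if $a$ lies in the Julia set of $f$ at some place, then the pair $(f,a)$ descends to a curve defined over $\Qbar$, and that there are only finitely many such curves of each degree. For polynomials, this proves the ``totally Fatou'' conjecture of DeMarco and Mavraki up to finitely many exceptions in each degree. It also proves the analogous statement, with no exceptions, for families with at least two moduli and for curves in moduli space that are not defined over $\Qbar$.
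\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

This article contains two theorems about the algebraic points in the Julia set of a degenerating family of polynomials. Let $X$ be an irreducible complex variety with function field $K=\C(X)$, and let
$$f(z)=c_dz^d+\cdots+c_1z+c_0\in K[z]$$
have degree $d\geq 2$. By a {\em place} of $K$ we mean the absolute value $|\cdot|_D=e^{-\ord_D}$ of a prime divisor $D$ on a normal birational model of $X$. Each place determines a non-archimedean Julia set $J_D(f)$. A point $a\in K$ is {\em wandering} if its orbit is infinite, and {\em totally Fatou} if it lies in none of the sets $J_D(f)$.

When $X$ is a curve, $J_D(f)$ often contains a Cantor set of Laurent series. The preperiodic ones are algebraic functions, and it is expected that no others are. DeMarco and Mavraki conjectured that, for a rational map over the function field of a curve over a number field, every point is preperiodic or totally Fatou \cite[Conjecture 1.3]{DMa}. We study this problem for polynomials, over a base of any dimension and with any complex constants.

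\head{Descent.}
If $a$ is wandering, there is a unique affine coordinate in which $a=0$ and $f(a)=1$. In this coordinate, $f$ defines a rational map from $X$ to the space of marked polynomials
$$\cP_d=\{c_dz^d+\cdots+c_1z+1: c_d\neq 0\}\subset\C^d .$$
Let $\Q(f,a)\subset K$ be the field generated by the normalized coefficients.

\begin{theorem}\label{descent}
If a wandering point $a\in K$ lies in the Julia set of $f$ at some place of $K$, then $\Q(f,a)$ has transcendence degree one over $\Q$.
\end{theorem}

Write $\MP_d$ for the space of affine conjugacy classes of polynomials of degree $d$.

\begin{cor}\label{families}
Suppose that the image of $X$ in $\MP_d$ has dimension at least two, or is a curve not defined over $\Qbar$. Then, over every finite extension of $K$:
\begin{enumerate}
\item every point is preperiodic or totally Fatou; and
\item if all critical points escape to $\infty$ at a place $D$, then every wandering point escapes at $D$.
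\end{enumerate}
\end{cor}

In particular, a critical point of such a family that lies in some $J_D(f)$ is preperiodic. For arbitrary polynomials over the Puiseux series this fails already in degree 3 \cite{Kiwi}.

\head{Curves over number fields.}
Call an irreducible curve $C\subset\cP_d$ {\em exceptional} if, for the tautological polynomial over $\C(C)$, the point $0$ is wandering but not totally Fatou. The polynomial case of the DeMarco--Mavraki conjecture asserts that no curve defined over $\Qbar$ is exceptional.

\begin{theorem}\label{finite}
For all $d\geq 2$ and $e\geq 1$, there are at most finitely many exceptional curves of degree $\leq e$ in $\cP_d$. Every exceptional curve is defined over $\Qbar$.
\end{theorem}

We do not prove that these finite sets are empty, so the conjecture itself is not completely settled (see \S\ref{exceptional}).

\head{Earlier work.}
Algebraic Julia points arise as an obstacle in the study of heights in families. DeMarco and Ghioca showed that a rational map can have irrational local canonical heights at transcendental Julia points \cite{DG}. DeMarco and Mavraki proved their theorem on the variation of canonical heights under the totally Fatou hypothesis, and they showed that this hypothesis holds for most points of a given map, in the sense of density \cite[Theorems 1.2 and 1.4]{DMa}. Points with bounded orbit are also the difficult case in Favre and Gauthier's work on Green functions of polynomial families \cite{FG}. The results above make no genericity assumption on the point and no assumption on the critical orbits.

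\head{Method.}
Theorem \ref{descent} reduces to a statement about a surface $S$ on which $f$ degenerates along a normal crossing divisor. Suppose that $a$ is a Julia point along one component. The orbit of $a$ spans a tree of disks, which is a non-archimedean form of the polynomial trees of DeMarco and McMullen \cite{DMc}. A finite part of this tree controls all of it (\S\ref{clusters}), and this lets us carry the Julia condition from one boundary component to the next (\S\ref{boundary}). The components reached in this way form an entire fiber of a fibration of $S$, and the pair $(f,a)$ is constant along the fibers (\S\ref{fibration}).

\head{Background.}
Besides resolution of singularities for surfaces and Stein factorization \cite[III.11.5]{Hartshorne}, we need two facts about valuations; see \cite[Ch.~VI]{ZS} and \cite[Lemma 2.45]{KM}.

First, in an extension of valued fields, the transcendence degree of the residue extension is at most that of the field extension.

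Second, let $k$ be algebraically closed of characteristic zero, and consider a nontrivial valuation on the function field of a surface over $k$. If it is trivial on $k$ and its residue field is transcendental over $k$, then it is a multiple of $\ord_D$ for a curve $D$ on some smooth projective model.


\bigskip
\section{Disks and orbits}
\label{disks}

Here we describe the bounded orbits of a polynomial $f$ over a discretely valued field $L$ of residue characteristic zero. The three lemmas are known in substance; compare \cite{Benedetto}, \cite{DMc}, \cite{Trucco} and especially \cite{FG}. We include short proofs of the forms we need.

\head{Disks.}
Let $B(p,r)$ denote the closed disk of radius $r>0$ about $p$ in the completed algebraic closure of $L$. A polynomial $g(p+z)=\sum g_jz^j$ maps $B(p,r)$ onto the disk about $g(p)$ of radius $\max_{j\geq1}|g_j|r^j$.

The filled Julia set $\cK$ is the set of points with bounded orbit. Every point outside $B(0,R)$ escapes to $\infty$, where
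\begin{equation}\label{escape}
R=\max\{1,\ |c_d|^{-1},\ |c_0/c_d|,\ldots,|c_{d-1}/c_d|\}.
\end{equation}
The Julia set $J$ consists of the points $p\in\cK$ such that no disk about $p$ lies in $\cK$; equivalently, the radii of the disks $f^n(B(p,r))$ are unbounded for every $r$. It is closed and totally invariant. Membership in $J$ is unaffected by an affine change of coordinate or an extension of the valued field.

After a finite extension and a conjugation, we may assume that $f$ is monic and that its critical points lie in $L$. Sums and products over $c$ will always run over the finite critical points, with multiplicity. We have $f'(p+z)=d\prod_c(z+p-c)$, and nonzero integers have absolute value 1. Integrating term by term shows that $f(B(p,r))$ has radius
\begin{equation}\label{radius}
r\prod_c\max\{r,|p-c|\}.
\end{equation}
If $|q-p|\neq|p-c|$ for all $c$, then a single term dominates, and so
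\begin{equation}\label{difference}
|f(q)-f(p)|=|q-p|\prod_c\max\{|q-p|,|p-c|\}.
\end{equation}
These two formulas do not require the valuation to be discrete.

\begin{lemma}\label{compact}
The set $J\cap L$ is precompact.
\end{lemma}

\begin{proof}
Let $p\in J\cap L$ and $r\in|L^*|$. Some $f^n(B(p,r))$ has radius $>R$, while $|f^n(z)-f^n(p)|\leq R$ for all $z\in\cK$. The residue classes of $B(p,r)$ that meet $\cK$ are therefore roots of a nonzero polynomial over the residue field. Thus $B(p,r)\cap J\cap L$ is covered by finitely many disks centered in $J\cap L$ whose radius is the next smaller element of $|L^*|$. The lemma follows by induction.
\end{proof}

\head{Bounded orbits.}
We write $a_n=f^n(a)$.

\begin{lemma}\label{trap}
Let $a\in L$ be a wandering point in $\cK\setminus J$. Then $\cK$ contains a critical point, and for some $\ell\geq1$ the iterate $f^\ell$ maps $B(a_\ell,|a_{2\ell}-a_\ell|)$ into itself.
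\end{lemma}

\begin{proof}
A disk about $a_n$ lies in $\cK$ if and only if it and all its images have radius $\leq R$. So there is a largest such disk $V_n=B(a_n,r_n)$, and $f(V_n)=V_{n+1}$. Two of these disks are equal or disjoint.

Suppose that $V_n$ contains no critical point for $n\geq n_0$. By (\ref{radius}), the radii $r_n$ with $n\geq n_0$ lie in a single coset of the discrete group $|L^*|$. Since $|a_n-c|$ belongs to this group and exceeds $r_n$, there is $\theta>1$ with $|a_n-c|\geq\theta r_n$ for all $c$ and all $n\geq n_0$. Then $f$ maps $B(a_n,\theta r_n)$ onto $B(a_{n+1},\theta r_{n+1})$. These larger disks lie in $\cK$, a contradiction.

Hence some critical point lies in infinitely many $V_n$, and the sequence $V_n$ is eventually periodic. Choose $\ell$ with $f^\ell(V_\ell)=V_\ell$. On $V_\ell$ the map $f^\ell$ does not increase distances, which gives the last assertion.
\end{proof}

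We say that a wandering point $a$ is {\em attracted} if the sequence $a_\ell,a_{2\ell},a_{3\ell},\ldots$ is Cauchy for some $\ell\geq 1$. It is {\em equidistant} if, for some $\ell\geq1$, all pairs of distinct terms of this sequence are at the same distance. Both conditions persist when $\ell$ is replaced by a multiple.

\begin{lemma}\label{types}
A wandering point $a\in L$ with bounded orbit satisfies exactly one of the following: it lies in $J$, it is attracted, or it is equidistant.
\end{lemma}

\begin{proof}
An equidistant point is not attracted, and it is not in $J$ by Lemma \ref{compact}. If $a\in J$ were attracted, the limit would be a periodic point in $J$, hence repelling. An infinite orbit cannot converge to a repelling cycle. So the cases are exclusive.

Now let $a\notin J$, and take $\ell$ as in Lemma \ref{trap}. In the coordinate $\zeta=(z-a_\ell)/(a_{2\ell}-a_\ell)$, the polynomial $f^\ell$ has integral coefficients. If $0$ has infinite orbit under its reduction, then $a$ is equidistant. Otherwise there is a multiple $\ell'$ of $\ell$ such that the reduction of $f^{\ell'}$ fixes the residue class of $a_{\ell'}$, with a multiplier $\lambda$ that is $0$, or $1$, or not a root of unity. In the coordinate $\zeta'=(z-a_{\ell'})/(a_{2\ell'}-a_{\ell'})$, the polynomial $f^{\ell'}$ then reduces to $1+\lambda\zeta'$. If $\lambda=0$, it is a strict contraction of the unit disk, and $a$ is attracted. In the other cases $0$ has infinite orbit under $1+\lambda\zeta'$, and $a$ is equidistant.
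\end{proof}


\bigskip
\section{Clusters}
\label{clusters}

This section shows that the behavior of a Julia orbit near a point of a surface is governed by finitely many rational functions.

Here and in \S\ref{boundary}, $S$ is a smooth projective surface over an algebraically closed field $k$ of characteristic zero, and $L=k(S)$. The polynomial $f\in L[z]$ is monic with critical points in $L$, and $a\in L$ is wandering. An irreducible curve $E$ on $S$, or on a blow-up of $S$, is called {\em Julia}, {\em attracted} or {\em equidistant} according to the behavior of $a$ for the absolute value $|\cdot|_E$.

\head{Monomials.}
Fix a Julia curve $E$, a smooth point $y\in E$, and local parameters $s,t$ at $y$ with $E=\{t=0\}$. Distances in this section are measured by $|\cdot|=|\cdot|_E$. Put $A=k[[s,t]]$ and embed $L$ in $k((s))((t))$. For $\phi\neq0$, define
$$\nu(\phi)=(\beta,\alpha)\quad\mbox{ if }\quad \phi=t^\beta\big(s^\alpha u(s)+O(t)\big),\quad u\in k[[s]]^*.$$
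This is a valuation for the lexicographic order $\geq$ on $\Z^2$. We write $\mu\succeq\mu'$ for the stronger condition that both coordinates of $\mu-\mu'$ are nonnegative. The function $\phi$ is {\em monomial at $y$} if $\phi\in t^\beta s^\alpha A^*$.

\head{Clusterings.}
Let $\Lambda\subset J_E(f)\cap L$ be a set with $a\in\Lambda$ and $f(\Lambda)\subset\Lambda$. It is precompact by Lemma \ref{compact}. A {\em clustering} of $\Lambda$ is a finite partition into sets $W_i$, with centers $p_i\in W_i$, such that
\begin{equation}\label{separated}
\diam W_i<|p_i-w|
\end{equation}
whenever $w\neq p_i$ is a center or a critical point. A cluster $W_i$ is {\em nontrivial} if it has more than one element.

\begin{lemma}\label{exist}
Let $\Lambda$ be the union of the orbit of $a$ and the orbits of those critical points that lie in its closure. Then $\Lambda$ has a clustering in which every nontrivial $W_i$ contains a point $p_i'$ with $0<|p_i'-p_i|<\diam W_i$.
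\end{lemma}

\begin{proof}
Every critical point in the closure of $\Lambda$ belongs to $\Lambda$. Choose $\eps>0$ smaller than the distance between any two distinct critical points, and smaller than the distance from $c$ to $\Lambda\setminus\{c\}$ whenever that distance is positive. Partition $\Lambda$ by the disks of radius $\eps$, and split each finite class into single points. If an infinite class contains a critical point, that point is unique and not isolated in $\Lambda$, and we take it as the center. In any other infinite class, precompactness provides two distinct points closer together than the diameter, and we take one of them as the center.
\end{proof}

Fix any $\Lambda$ with a clustering. For each nontrivial $W_i$, choose $\rho_i$ among the differences $q-p_i$, $q\in W_i$, so that $\nu(\rho_i)$ is least. This is possible because precompactness gives:
\begin{equation}\label{fewvalues}
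\mbox{$\nu(p-q)$ takes finitely many values on pairs in $\Lambda$ with $|p-q|\geq\eps$,}
\end{equation}
for every $\eps>0$. Let $\Sigma$ be the finite set consisting of the $\rho_i$ and the differences $p_i-w$ in (\ref{separated}). The clustering is {\em adapted to $y$} if every element of $\Sigma$ is monomial at $y$ and the set $\nu(\Sigma)$ is totally ordered by $\succeq$.

\begin{prop}\label{monomial}
If $\Lambda$ has a clustering adapted to $y$, then $p-q$ is monomial at $y$ for all distinct $p,q\in\Lambda$.
\end{prop}

We assume that the clustering is adapted for the rest of this section.

\head{Local form.}
Let $W_i$ be nontrivial, and let $\delta\geq1$ be the local degree of $f$ at $p_i$. By (\ref{separated}) and adaptedness, $\rho_i/(p_i-c)\in tA$ for every critical point $c\neq p_i$. Integrating $f'$ gives
$$f(p_i+\rho_iz)-f(p_i)=b\,z^\delta\big(1+t\,h(z)\big),\qquad b=\frac d\delta\,\rho_i^\delta\prod_{c\neq p_i}(p_i-c),$$
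with $h\in A[z]$. The element $b$ is monomial at $y$. For $p\in W_i$ put $z_p=(p-p_i)/\rho_i$, so that $\nu(z_p)\geq0$ and
\begin{equation}\label{center}
f(p)-f(p_i)=b\,z_p^\delta\big(1+t\,h(z_p)\big).
\end{equation}
If $p,q\in W_i$, $z_p\neq0$ and $u=z_q/z_p$, then
\begin{equation}\label{pair}
f(p)-f(q)=b\,z_p^\delta\,(1-u)\big(1+u+\cdots+u^{\delta-1}+t\,h^*(z_p,u)\big)
\end{equation}
for a polynomial $h^*$ with coefficients in $A$.

\head{Generation.}
For distinct $p,q\in\Lambda$, let $N(p,q)\geq1$ be the least $n$ for which $f^n(B(p,|p-q|))$ has radius greater than $\diam\Lambda$. It is finite because $p$ is a Julia point. It depends only on the disk $B(p,|p-q|)$, and it does not increase when the disk is enlarged.

Fix $p$ in a nontrivial cluster $W_i$. Put $\mu_0=\nu(p-p_i)$, with $\mu_0=\infty$ if $p=p_i$, and define an increasing function on $\Z^2$ by
$$\Phi(\mu)=\mu+(\delta-1)\min\{\mu,\mu_0\}+\sum_{c\neq p_i}\nu(p_i-c).$$
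For $q\in W_i\setminus\{p\}$, set $q^*=p_i$ if $\nu(p-q)=\mu_0$, and $q^*=q$ otherwise. Then
\begin{equation}\label{push}
\nu\big(f(p)-f(q^*)\big)=\Phi\big(\nu(p-q)\big),\qquad N\big(f(p),f(q^*)\big)=N(p,q)-1.
\end{equation}
Indeed, if $\nu(p-q)=\mu_0$, the first equality follows from (\ref{center}). If $\nu(p-q)>\mu_0$, it follows from (\ref{pair}), where $u$ has residue $1$. If $\nu(p-q)<\mu_0$, it follows from (\ref{pair}) with $p$ and $q$ exchanged, where $u$ has residue $0$. Comparing first coordinates with (\ref{radius}), we see that $|f(p)-f(q^*)|$ is the radius of $f(B(p,|p-q|))$. This gives the second equality.

\begin{lemma}\label{order}
For each $p\in\Lambda$, the set $M(p)=\{\nu(p-q):q\in\Lambda,\ q\neq p\}$ is totally ordered by $\succeq$.
\end{lemma}

\begin{proof}
We show by induction on $N(p,q)$ that $\nu(p-q)\succeq\mu$ for every $\mu\in M(p)$ with $\mu\leq\nu(p-q)$.

Let $p\in W_i$. The points of another cluster $W_j$ contribute the single value $\nu(p_i-p_j)$ to $M(p)$. By adaptedness these values are totally ordered by $\succeq$. If $W_i$ is nontrivial, they are all $\preceq\nu(\rho_i)$ and different from it, and $\nu(\rho_i)$ is the least of the values contributed by $W_i$. So we need only treat the case where $q\in W_i$ and $\mu$ is contributed by $W_i$.

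By (\ref{push}), both $\Phi(\mu)$ and $\Phi(\nu(p-q))$ belong to $M(f(p))$, and the inductive hypothesis gives $\Phi(\nu(p-q))\succeq\Phi(\mu)$. Unless $\mu<\mu_0<\nu(p-q)$, the difference of these two values is $1$ or $\delta$ times $\nu(p-q)-\mu$, and we are done. In the remaining case, the same argument gives $\nu(p-q)\succeq\mu_0$. Applied to the pair $(p,p_i)$, for which $N(p,p_i)\leq N(p,q)$, it also gives $\mu_0\succeq\mu$.
\end{proof}

\head{Proof of Proposition \ref{monomial}.}
For $m\geq1$, consider the ring
$$A_m=A+t^m\,k((s))[[t]].$$
It is local with residue field $k$: an element is a unit exactly when its reduction modulo $t$ is a unit of $k[[s]]$. We have $tA_m\subset A_{m+1}$ and $\bigcap_m A_m=A$.

Call $\phi\in L^*$ {\em $m$-monomial} if $\phi\in t^\beta s^\alpha A_m^*$, where $(\beta,\alpha)=\nu(\phi)$. These elements form a group. Moreover, $\phi$ is $m$-monomial as soon as some positive power of it is, because every unit of $A_m$ is the product of elements of $A^*$ and $1+t^mk((s))[[t]]$, and so has all its roots in $A_m^*$.

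Every $\phi\in L^*$ is $1$-monomial. Assume that all differences of distinct points of $\Lambda$ are $m$-monomial. It suffices to prove that each difference $p-q$ is $(m+1)$-monomial, and we do this by induction on $N(p,q)$. Note first that $\nu(z_p)\succeq0$ for $p\neq p_i$ in a cluster $W_i$, by Lemma \ref{order}. Hence $z_p\in A_m$.

If $p\in W_i$ and $q\in W_j$ with $i\neq j$, then $(p-p_i)/(p_i-p_j)$ and $(q-p_j)/(p_i-p_j)$ lie in $tA_m$. Therefore
$$p-q\in(p_i-p_j)(1+tA_m),$$
and $p-q$ is $(m+1)$-monomial.

Now let $p,q\in W_i$, labeled so that $\nu(z_q)\geq\nu(z_p)$. Put $u=z_q/z_p$, so that $p-q=\rho_iz_p(1-u)$. By (\ref{push}),
$$N(f(p),f(p_i))<N(p,p_i)\leq N(p,q).$$
Thus $f(p)-f(p_i)$ is $(m+1)$-monomial, and by (\ref{center}) so are $z_p^\delta$ and $z_p$. It remains to treat $1-u$. By Lemma \ref{order}, either $u=0$ or $\nu(u)\succeq0$.

If $|u|<1$, then $u\in tA_m$, and $1-u$ is a unit of $A_{m+1}$. If $|u|=1$, then $N(q,p_i)=N(p,p_i)$, so $z_q$ is also $(m+1)$-monomial and $u\in A_{m+1}$. When the residue of $u$ in $k$ is different from $1$, again $1-u$ is a unit. When the residue is $1$, the last factor in (\ref{pair}) is a unit of $A_{m+1}$, with residue $\delta$. In this case $\nu(p-q)>\nu(p-p_i)$, so $q^*=q$ and $N(f(p),f(q))<N(p,q)$. Hence $f(p)-f(q)$ is $(m+1)$-monomial, and (\ref{pair}) shows that $1-u$ is too.
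\qed

\bigskip
A {\em monomial valuation} at $y$ is determined by weights $v(t),v(s)\geq0$. It assigns to a power series the least weight of the monomials appearing in it.

\begin{cor}\label{nearby}
Suppose that $\Lambda$ has a clustering adapted to $y$. Then $a$ is a Julia point for every monomial valuation $v$ at $y$ with rational weights $v(t)>0$ and $v(s)\geq0$.
\end{cor}

\begin{proof}
For distinct $p,q\in\Lambda$ with $\nu(p-q)=(\beta,\alpha)$, Proposition \ref{monomial} gives $v(p-q)=\beta v(t)+\alpha v(s)$. By Lemma \ref{order}, $(\beta,\alpha)\succeq\mu$ for some $\mu\in\nu(\Sigma)$, so $\alpha$ is bounded below. Thus $\beta\to\infty$ implies $v(p-q)\to\infty$. The converse holds by (\ref{fewvalues}). Consequently the orbit of $a$ has the same Cauchy sequences for $v$ as for $\ord_E$. For $v$, the orbit is therefore precompact, and $a$ is neither attracted nor equidistant. Apply Lemma \ref{types}.
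\end{proof}


\bigskip
\section{Boundary divisors}
\label{boundary}

We now follow the Julia condition along the divisor where $f$ degenerates.

Let $\Delta\subset S$ be a simple normal crossing divisor containing the poles of $a$ and of the coefficients of $f$. Since $f$ is monic, the critical points are regular off $\Delta$. So are all iterates of $a$ and of the critical points. A {\em corner} is a point where two components of $\Delta$ meet. When we blow up a corner, we replace $\Delta$ by its reduced total transform.

\head{Smooth points.}
Away from the corners, two points of the orbit cannot collide along a curve that meets a Julia component.

\begin{lemma}\label{nozeros}
Let $E$ be a Julia component of $\Delta$, let $y\in E$ be a point that is not a corner, and let $t$ be a local equation of $E$. For all $i\neq j$, the function $a_i-a_j$ is a power of $t$ times a unit at $y$.
\end{lemma}

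\begin{proof}
Let $A=k[[s,t]]$ be the completed local ring at $y$. The coefficients of $f$ lie in $A[1/t]$, and the bounded orbit of $a$ lies in $t^{-M}A$ for some $M$. If the lemma fails, then for some $i<j$ the difference $a_j-a_i$ is divisible in $A[1/t]$ by a prime element $\pi\in A$ that does not divide $t$. By Weierstrass preparation, each
$$F_n=A[1/t]/(\pi^n)$$
is a finite-dimensional local algebra over $k((t))$, in which the image of $A$ is bounded. The algebra $F_1$ is a valued field with residue field $k$.

Put $g=f^{j-i}$ and $b_l=g^l(a_i)$. All $b_l$ are congruent modulo $\pi$. Let $\lambda$ be the image of $g'(b_0)$ in $F_1$. Replacing $g$ by an iterate, we may assume that if $|\lambda|=1$, then the residue of $\lambda$ is $1$ or is not a root of unity. Taking divided differences, we can write
\begin{equation}\label{divided}
b_{l+1}-b_l=\big(g'(b_0)+\pi w_l\big)(b_l-b_{l-1}),
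\end{equation}
with all $w_l$ in $t^{-M'}A$ for some $M'$.

Let $\pi^m$ be the exact power of $\pi$ dividing $b_1-b_0\neq0$. The sequence $(b_l-b_0)/\pi^m$ is $t$-adically precompact, by Lemma \ref{compact}. So is its image in $F_1$, which by (\ref{divided}) is a fixed nonzero multiple of $1+\lambda+\cdots+\lambda^{l-1}$. These sums are unbounded if $|\lambda|>1$, and they have distinct residues if $|\lambda|=1$. Hence $|\lambda|<1$.

It follows that the powers of $g'(b_0)$ tend to $0$ in every $F_n$. In $F_n$, the product of the first $l$ factors $g'(b_0)+\pi w_1,\ldots,g'(b_0)+\pi w_l$ has the form
$$\sum_{r<n}g'(b_0)^{l-r}\pi^re_{r,l},\qquad e_{r,l}\in t^{-rM'}A,$$
so it tends to $0$ as well. Thus $b_{l+1}-b_l\to0$ in every $F_n$. Any $t$-adic accumulation point of this sequence in $t^{-M}A$ is then divisible by all powers of $\pi$, and so is $0$. By precompactness, $|b_{l+1}-b_l|_E\to0$. This means that $a$ is attracted, contrary to Lemma \ref{types}.
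\end{proof}

\head{Edges.}
Let $y$ be a corner, with $\Delta=\{st=0\}$ near $y$. For $x\in[0,1]$, let $v_x$ be the monomial valuation at $y$ with
$$v_x(t)=1-x,\qquad v_x(s)=x.$$
For rational $x$, it is a multiple of the order along a curve $E_x$. Here $E_0=\{t=0\}$, $E_1=\{s=0\}$, and the other $E_x$ are obtained by blowing up corners repeatedly. These blow-ups subdivide $[0,1]$ into intervals, one for each corner above $y$, and the $v_x$ in an interval are the monomial valuations at that corner, up to scale. The intervals can be made arbitrarily short.

For $\phi\in L^*$, the function $x\mapsto v_x(\phi)$ is continuous and piecewise affine, with finitely many pieces and integer coefficients. If $\phi$ is regular off $\Delta$, its Newton polygon shows in addition that:
\begin{itemize}
\item the function $x\mapsto v_x(\phi)$ is concave;
\item it fails to be affine near $x\in(0,1)$ only if $x$ is rational and a component of $\{\phi=0\}$ not contained in $\Delta$ meets $E_x$ away from the corners; and
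\item if it is affine on the interval of a corner, then $\phi$ is monomial at that corner.
\end{itemize}

\begin{prop}\label{edge}
Suppose that $E_0$ is Julia. Let $\xi$ be the supremum of the $x\in[0,1]$ such that $E_{x'}$ is Julia for all rational $x'\leq x$. Then:
\begin{enumerate}
\item $\xi$ is positive and rational;
\item $v_x(a_i-a_j)$ is an affine function of $x\in[0,\xi]$, for all $i\neq j$; and
\item $E_\xi$ is equidistant, unless $\xi=1$ and $E_1$ is Julia.
\end{enumerate}
\end{prop}

\begin{proof}
{\em Positivity.} Take the clustering of Lemma \ref{exist} for $E_0$. Blowing up the corner on $E_0$ a total of $n$ times replaces $t$ by $t/s^n$, and changes $\nu=(\beta,\alpha)$ into $(\beta,\alpha+n\beta)$. This preserves the lexicographic order, so the finite set $\Sigma$ can be kept fixed. For large $n$, its elements are monomial at the new corner and their values are totally ordered by $\succeq$. Corollary \ref{nearby} gives $\xi>0$.

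\medskip
{\em Affine differences.} Statement (2) follows from Lemma \ref{nozeros}, applied to the curves $E_x$ with $0<x<\xi$.

By (\ref{escape}) and continuity in $x$, the numbers $v_x(a_n)$ are bounded below, uniformly in $n$ and $x\in[0,\xi]$. We will combine this with a property of concave functions:
\begin{itemize}
\item[$(*)$] if a sequence of concave functions on $[0,\xi]$ is uniformly bounded below and tends to $\infty$ at one point, then it tends to $\infty$ at every point of $(0,\xi)$.
\end{itemize}

\medskip
{\em Persistence of a clustering.} Fix a rational $x_0\in(0,\xi)$, and take the set $\Lambda$ and the clustering of Lemma \ref{exist} for $E_{x_0}$. We claim that this is a clustering for $E_x$, for every rational $x\in[x_0,\xi)$.

Each point of $\Lambda$ is regular off $\Delta$ and is a $v_{x_0}$-limit of points $a_n$. By $(*)$, it is the limit of the same sequence for every $v_x$ with $0<x<\xi$. So $\Lambda$ lies in the Julia set at each such $E_x$, and by (2) the function $v_x(p-q)$ is affine on $(0,\xi)$ for all distinct $p,q\in\Lambda$. It follows that, for distinct $p,q,q'\in\Lambda$, the function
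$$v_x(p-q)-v_x(p-q')$$
is positive throughout $(0,\xi)$, or negative throughout, or zero. For if it changed sign, then $v_x(q-q')$ would be the minimum of two affine functions that cross. Thus (\ref{separated}) persists when $w$ is a center.

Let $W_i$ be nontrivial. Put $p=p_i$ and $p'=p_i'$, and choose $q\in W_i$ farthest from $p$ for $v_{x_0}$. By the previous paragraph, $q$ is farthest from $p$ and $v_x(p'-p)>v_x(q-p)$ for all $x\in(0,\xi)$. It remains to prove that
\begin{equation}\label{nocrossing}
v_x(p-c)<v_x(q-p)
\end{equation}
for all critical points $c\neq p$ and all $x\in[x_0,\xi)$. This holds at $x_0$. Suppose that it first fails at $x_1<\xi$.

Near $x_1$ we have $v_x(p-c)<v_x(p'-p)$ for all $c\neq p$, so (\ref{difference}) gives
$$\sum_{c\neq p}v_x(p-c)=v_x\big(f(p')-f(p)\big)-\delta\,v_x(p'-p),$$
where $\delta$ is the local degree at $p$. The right side is affine, and each term on the left is concave. So each $v_x(p-c)$ is affine near $x_1$. The functions $v_x(q-p)-v_x(p-c)$ are therefore affine near $x_1$ and positive to its left, and at least one of them vanishes at $x_1$. On a punctured neighborhood of $x_1$, formula (\ref{difference}) now gives
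$$v_x\big(f(q)-f(p)\big)=\delta\,v_x(q-p)+\sum_{c\neq p}\min\{v_x(q-p),\,v_x(p-c)\}.$$
The left side is affine, but the slope of the right side drops at $x_1$. This contradiction proves (\ref{nocrossing}) and the claim.

\medskip
{\em Rationality.} Suppose that $\xi$ is irrational. Form the finite set $\Sigma$ from the clustering above, taking $\rho_i=q-p$. Blow up until $\xi$ lies in a short interval $[x^-,x^+]$ with $x^->x_0$, and let $y'\in E_{x^-}$ be the corresponding corner. Each $\rho_i$ minimizes $\nu$ at $y'$, because it minimizes $v_x$ for all $x\in[x^-,\xi)$.

The elements of $\Sigma$ are regular off $\Delta$. Their valuations are affine near the irrational point $\xi$, with integer coefficients, so any two of these functions either coincide near $\xi$ or differ at $\xi$. If the interval is short enough, the elements of $\Sigma$ are therefore monomial at $y'$, with values totally ordered by $\succeq$. By Corollary \ref{nearby}, $E_x$ is Julia for all rational $x\in[x^-,x^+)$. This contradicts the definition of $\xi$ and proves (1).

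\medskip
{\em The endpoint.} The orbit of $a$ is bounded for $v_\xi$. If $E_\xi$ were attracted, then $(*)$, applied to $v_x(a_{(n+1)\ell}-a_{n\ell})$, would show that $E_{x_0}$ is attracted. If $\xi<1$ and $E_\xi$ were Julia, then the positivity argument, applied at the corner of $E_\xi$ facing $E_1$, would contradict the definition of $\xi$. So (3) follows from Lemma \ref{types}.
\end{proof}


\bigskip
\section{The fibration}
\label{fibration}

With the local statements in place, we can prove the descent theorem and its corollary. An example follows the proofs.

\head{Proof of Theorem \ref{descent}.}
Normalize so that $a=0$ and $f(a)=1$, and suppose that $a\in J_D(f)$. Let $F=\Q(f,a)$, and let $m$ be its transcendence degree. The restriction of $\ord_D$ to $F$ is nontrivial, since otherwise the filled Julia set would be the unit disk and $J_D(f)$ would be empty. So $m\geq1$. We assume that $m\geq2$ and derive a contradiction in five steps.

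\begin{enumerate}

\bigskip
\item {\em Reduction to a surface.}
The model of $X$, the divisor $D$ and the polynomial $f$ are defined over a finitely generated field $k'\subset\C$. The residue field $k'(D)$ has transcendence degree over $\Q$ one less than $k'(X)$. Hence the residue field of $F\subset k'(X)$ has transcendence degree at least $m-1$. Choose $u_1,\ldots,u_{m-1}\in F$ with algebraically independent residues, and let $k$ be the algebraic closure of $\Q(u_1,\ldots,u_{m-2})$ in $\overline F$.

Let $L$ be a finite extension of $Fk$ containing the critical points of $f$ and a $(d-1)$-st root of its leading coefficient. It has transcendence degree two over $k$. Extend the valuation to $L$. The extension is trivial on $k$, and its residue field is transcendental over $k$. It is therefore given by a curve $E$ on a smooth projective model $S$ of $L/k$.

Conjugate $f$ over $L$ to be monic. After blowing up $S$, we may choose $\Delta$ as in \S\ref{boundary} so that $E$ is a Julia component of $\Delta$.

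\bigskip
\item {\em The Julia components.}
For each corner of $\Delta$ and each Julia component through it, blow up corners until the curve $E_\xi$ of Proposition \ref{edge} appears. This takes finitely many blow-ups. On the new surface, let $U$ be the connected component containing $E$ of the union of the Julia components of $\Delta$.

A curve $E_\xi$ with $\xi<1$ is not Julia. So every corner on $U$ corresponds to an interval contained in one of the intervals $[0,\xi]$. By Proposition \ref{edge}, the components $Y_1,\ldots,Y_r$ of $\Delta$ that meet $U$ without lying in it are equidistant, and every difference $a_i-a_j$ with $i\neq j$ is monomial at every corner on $U$. Lemma \ref{nozeros} applies at the other points of $U$. Consequently, any component of the divisor of $a_i-a_j$ that meets $U$ is a component of $U$ or one of $Y_1,\ldots,Y_r$.

\bigskip
\item {\em Ratios of differences.}
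Choose a single $\ell$ that satisfies the definition of equidistance for all of $Y_1,\ldots,Y_r$, and put $b_n=a_{n\ell}$ for $n\geq1$. For $n\neq n'$, the function
$$\psi_{n,n'}=\frac{b_n-b_{n'}}{b_2-b_1}$$
has order zero along $Y_1,\ldots,Y_r$. Each component of its divisor is therefore contained in $U$ or disjoint from $U$.

\bigskip
\item {\em The set $U$ is a fiber.}
By Lemma \ref{compact}, the sequence $b_n$ has a subsequence that is Cauchy for each of the finitely many components of $U$. So some $\psi=\psi_{n,n'}$ vanishes along all of them. By step (3), $\psi$ is regular near $U$, and its zero set there is exactly $U$.

After blowing up points outside $U$, we may assume that $\psi:S\to\P^1$ is a morphism. Let $S\to C\to\P^1$ be its Stein factorization. Since $U$ is a connected component of $\psi^{-1}(0)$, it is an entire fiber of $S\to C$.

A curve dominating $C$ meets this fiber without lying in it. By step (3) again, the functions $\psi_{n,1}$, $n\geq2$, have neither zeros nor poles on the generic fiber. They all belong to $k(C)$.

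\bigskip
\item {\em Conclusion.}
Use the coordinate $(z-b_1)/(b_2-b_1)$. In it, $f^\ell$ sends $\psi_{n,1}$ to $\psi_{n+1,1}$, and these are infinitely many distinct elements of $k(C)$. By interpolation, $f^\ell$ has coefficients in $k(C)$.

The critical points and fixed points of $f$ are among those of $f^\ell$, and a power of the leading coefficient of $f$ is that of $f^\ell$. Hence the coefficients of $f$ are algebraic over $k(C)$. So is $a$, because $f^\ell(a)=0$ in this coordinate. It follows that $F$, and with it $L$, is algebraic over $k(C)$. But $L$ has transcendence degree two over $k$.

\end{enumerate}
\qed

\head{Proof of Corollary \ref{families}.}
The hypothesis is unchanged by a finite extension of $K$. Suppose that a wandering point $a$ is not totally Fatou. By Theorem \ref{descent}, the image of $X$ in $\cP_d$ lies in a curve defined over $\Q$. The map $\cP_d\to\MP_d$ is also defined over $\Q$, so the image of $X$ in $\MP_d$ is a point or is dense in a curve defined over $\Qbar$. This proves (1).

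If all critical points escape at $D$, then Lemma \ref{trap} shows that a wandering point with bounded orbit lies in $J_D(f)$. So (2) follows from (1).
\qed

\head{Transcendental series.}
Let $\alpha\in\C$ be transcendental, and consider
$$f(z)=\frac{z(z-1)(z-\alpha)}{t}$$
at the place $t=0$ of $\C(t)$. The preimage of the unit disk consists of three disks of radius $|t|$, each mapped isomorphically onto it. The Julia set is therefore a Cantor set in $\C[[t]]$, with one power series for each infinite sequence of three symbols.

A conjugacy class contains only finitely many polynomials of the form $cz(z-1)(z-\alpha')$. Since $\alpha$ and $t$ are algebraically independent over $\Q$, the curve traced by $f$ in $\MP_3$ is not defined over $\Qbar$. By Corollary \ref{families}, a series in the Julia set is algebraic over $\C(t)$ if and only if its sequence of symbols is eventually periodic.


\bigskip
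\section{Exceptional curves}
\label{exceptional}

It remains to pass from families of higher dimension to individual curves. This is possible because the Fatou condition is witnessed by finitely many inequalities.

\head{A finite criterion.}
Let $a$ be a wandering point of a polynomial $f$ over a discretely valued field of residue characteristic zero. By (\ref{escape}) and Lemma \ref{trap}, $a$ lies outside the Julia set if and only if
\begin{enumerate}
\item[(i)] $|a_n|>R$ for some $n$; or
\item[(ii)] for some $\ell\geq1$, with $\rho=a_{2\ell}-a_\ell$, all coefficients of the polynomial $\big(f^\ell(a_\ell+\rho z)-a_\ell\big)/\rho$ have absolute value $\leq1$.
\end{enumerate}

\head{Proof of Theorem \ref{finite}.}
By Theorem \ref{descent}, an exceptional curve is a component of a curve defined over $\Q$, so it is defined over $\Qbar$.

Suppose that there are infinitely many exceptional curves of degree $\leq e$. Their closures in $\P^d$ give an infinite subset of a Chow variety. Let $T$ be an irreducible component of positive dimension of the Zariski closure of this subset. We normalize the universal curve over $T$, and replace $T$ by a smooth open subset of a finite cover. This yields a smooth projective family of connected curves $X\to T$ and a rational map $X\dashrightarrow\cP_d$ such that:
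\begin{enumerate}
\item each fiber $X_\tau$ maps birationally to the corresponding curve in $\cP_d$;
\item that curve is exceptional for a Zariski dense set of $\tau\in T$; and
\item the zeros and poles of the nonzero coefficients $c_j\in\C(X)$ lie on finitely many disjoint sections of $X\to T$.
\end{enumerate}
The Julia set is empty at a place where all nonzero coefficients are units. So one of these sections, say $D$, has the following property: for a Zariski dense set $T'$ of parameters $\tau$, the point $0$ is a wandering Julia point at the place $D\cap X_\tau$ of $X_\tau$.

The point $0$ is wandering over $\C(X)$, because it is wandering on these fibers. The image of $X$ in $\cP_d$ has dimension at least two, because $\dim T>0$. By Theorem \ref{descent}, $0\notin J_D(f)$. Hence (i) or (ii) holds at $D$, for a fixed $n$ or $\ell$.

This condition is a finite set of inequalities among the orders along $D$ of finitely many rational functions on $X$. For all $\tau$ in a dense open subset of $T$, the restrictions of these functions to $X_\tau$ have the same orders at $D\cap X_\tau$. So (i) or (ii) holds there as well. Taking $\tau\in T'$ gives a contradiction.
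\qed

\head{The remaining cases.}
When $\Q(f,a)$ has transcendence degree one, the natural replacement for $S$ is an arithmetic surface. Our arguments give no control at its archimedean places or in residue characteristic $\leq d$, and we do not know whether an exceptional curve exists. The proof is also limited to polynomials, since it relies on the total invariance of $\infty$, notably in Lemmas \ref{compact} and \ref{nozeros}.

\bigskip

\end{document}
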